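\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\HH{\mathbb H}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Almost convexity of $3$-manifold groups]{Almost convexity of $3$-manifold groups and cone types in arbitrary generating sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the fundamental group of a closed orientable $3$-manifold is almost convex with respect to some finite generating set if and only if no prime summand is a Sol manifold. Thus the seesaw words which Sol shares with the lamplighter groups are the only obstruction in dimension three. We also show that a group with finitely many cone types is finitely presented and has Dehn function at most $n^{O(\log n)}$. Consequently lamplighter groups, $SL_3(\Z)$ and $\mathrm{Out}(F_n)$, for $n\ge3$, have infinitely many cone types with respect to every finite generating set.
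\end{abstract}

\maketitle

\section{Introduction}

This paper determines which closed orientable $3$-manifolds have an almost convex fundamental group. A Cayley graph is almost convex if nearby points of a ball can be joined by a short path within that ball. Cannon \cite{cannon} introduced this condition as a way of building Cayley graphs efficiently, and verified it for cocompact groups of hyperbolic and Euclidean isometries.

Cleary and Taback \cite{ct} describe a simple way in which it can fail. In a lamplighter group, consider the element which lights the bulbs at positions $n$ and $-n$. The bulbs can be visited in either order, so moving the cursor away from the origin in either direction shortens the element. These {\em seesaw words} lie between two parts of a ball which are close together but are joined inside the ball only by long paths. Cannon, Floyd, Grayson and Thurston \cite{cfgt} had used elements of the same shape to show that lattices in Sol are never almost convex, and Miller and Shapiro \cite{ms} adapted this to the solvable Baumslag--Solitar groups.

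Shapiro and Stein \cite{ss} proved that closed manifolds with any of the other seven geometries have almost convex groups, for suitable generating sets. To our knowledge the non-geometric case has remained open. These groups are known to be autostackable \cite{bhs}, and automatic in the absence of Nil and Sol summands \cite{echlpt}, but those structures are not built from geodesics. Since almost convexity depends on the generating set \cite{thiel}, one cannot simply pass to a finite cover or a quasi-isometric model.

In Theorem \ref{thm:main} we prove that {\em the fundamental group of a closed orientable $3$-manifold is almost convex for some finite generating set exactly when no prime summand is a Sol manifold}. The main case is that of graph manifolds, with arbitrary gluing maps. In Section \ref{sec:geodesics} we adjoin many powers of the fibers to a generating set, and compute the word metric on each gluing torus up to an additive constant. We then show, by making two geodesics cross in a planar strip, that word length is coarsely convex along every fiber. Section \ref{sec:convexity} deduces almost convexity and handles hyperbolic pieces and connected sums.

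Finally, in Section \ref{sec:cones} we turn to a second consequence of seesaw words. Cleary, Elder and Taback \cite{cet} showed that they force infinitely many cone types, and applied this to particular generating sets of the lamplighter groups. We give obstructions which apply to every generating set. Theorem \ref{thm:cones} states that {\em a group with finitely many cone types is finitely presented, with Dehn function at most $n^{O(\log n)}$}. Such groups were known to have solvable word problem \cite{bh}. Finite presentability was known under the falsification by fellow traveller property of Neumann and Shapiro \cite{ns}, which Elder \cite{elder} showed to be a strictly stronger condition on a Cayley graph.

\section{Background}

\subsection{Convexity conditions}

Given a group $G$ with finite generating set $X$, we write $|g|$ for word length, $d$ for the word metric, and $B(n)$ for the ball of radius $n$ about the identity.

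\begin{definition}
The pair $(G,X)$ is {\em almost convex} if for each $k$ there is $N(k)$ such that, for all $n$, any $y,y'\in B(n)$ with $d(y,y')\le k$ are joined in $B(n)$ by a path of length at most $N(k)$. It is {\em minimally almost convex} if, for all large $n$, any two points of $B(n)$ at distance $2$ are joined in $B(n)$ by a path of length less than $2n$.
\end{definition}

For almost convexity it suffices to check $k=2$ \cite{cannon}. We use two reformulations. The first tolerates additive errors.

\begin{lemma}\label{lem:robust}
The pair $(G,X)$ is almost convex if and only if there is a constant $c$ with the following property. For each $K$ there is $N$ such that any $y,y'$ with $d(y,y')\le K$ are joined by a path of length at most $N$ on which word length is at most $\max(|y|,|y'|)+c$.
\end{lemma}

\begin{proof}
Almost convexity gives the property with $c=0$. Conversely, let $n\ge c$ and let $y,y'\in B(n)$ be at distance at most $2$. Move each at most $c$ steps along a geodesic into $B(n-c)$, and apply the property with $K=2c+2$.
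\end{proof}

In particular, almost convexity persists when $X$ is replaced by the ball $B(R)$, since the new word length is $\lceil |g|/R\rceil$.

\begin{lemma}\label{lem:linear}
If $(G,X)$ is almost convex, there is $C$ such that any $y,y'\in B(n)$ are joined in $B(n)$ by a path which stays within $C\,d(y,y')$ of $y$.
\end{lemma}

\begin{proof}
Suppose a path lies in $B(m+1)$ and has its endpoints in $B(m)$. Replace each vertex outside $B(m)$ by a neighbor in $B(m)$, and join consecutive vertices in $B(m)$ by paths of length at most $N(3)$. The new path lies within $N(3)+1$ of the old one. Starting with a geodesic from $y$ to $y'$, we reach $B(n)$ after at most $d(y,y')$ repetitions.
\end{proof}

\subsection{Three-manifolds}

We refer to \cite{afw} for the following consequences of geometrization. A closed orientable prime $3$-manifold is either geometric, or can be cut along incompressible tori and one-sided Klein bottles into hyperbolic manifolds and Seifert manifolds with hyperbolic base orbifold. In the second case the fibers on the two sides of a cut do not match. By a {\em graph manifold} we mean a connected union $W$ of Seifert manifolds from such a decomposition. It may be closed, and it may consist of a single Seifert manifold with boundary.

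Let $G=\pi_1(W)$. The universal cover $\widetilde W$ is a union of {\em pieces} $P_v$, indexed by the vertices of a tree. Adjacent pieces meet in a plane, called a {\em wall}, which separates $\widetilde W$. The following hold.

\begin{enumerate}
\item Each piece is a product $P_v=B_v\times\R$, on which its stabilizer acts cocompactly by isometries. The base $B_v$ is a convex subset of $\HH^2$ bounded by disjoint lines. It is quasi-isometric to a tree, and the nearest point projection of one boundary line to another has uniformly bounded diameter.
\item The translations of the {\em fibers} $\{b\}\times\R$ which belong to $G$ form a cyclic group $\langle z_v\rangle$, and $gz_vg^{-1}=z_{gv}^{\pm1}$. We scale heights so that $z_v$ translates by $1$.
\item If $v$ and $w$ are adjacent, then $z_v$ and $z_w$ commute and generate a group acting cocompactly on the wall $P_v\cap P_w$.
\end{enumerate}

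We write $\bar p\in B_v$ for the base point of $p\in P_v$. We fix a $G$-invariant Riemannian metric $d_0$ on $\widetilde W$, and identify $G$ with an orbit in $\widetilde W$. There are finitely many orbits of pieces and walls, so all constants below are uniform over them.

\section{Geodesics in graph manifold groups}\label{sec:geodesics}

\subsection{Twisting coordinates}

Let $E$ be a wall of a piece $P$, lying over a boundary line $\lambda$ of its base. To each point $p$ on the same side of $E$ as $P$ we assign a fiber $F_E(p)$ of $P$ contained in $E$. If $p\in P$, it is the fiber over the projection of $\bar p$ to $\lambda$. If $p$ lies beyond another wall $E'$ of $P$, it is the fiber over a fixed point in the projection to $\lambda$ of the boundary line under $E'$.

We need a height function for each piece which ignores the fibers of all other pieces. Similar coordinates underlie the work of Hagen, Russell, Sisto and Spriano \cite{hrss}. Our construction uses the method of Barge and Ghys \cite{bg}.

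\begin{lemma}\label{lem:tau}
There are functions $\tau_v\colon\widetilde W\to\R$, uniformly coarsely Lipschitz for $d_0$, such that for all $w$, all $p\in P_w$ and all $k\in\Z$,
$$\tau_v(z_w^kp)-\tau_v(p)=\begin{cases}k+O(1)&\text{if }w=v,\\ O(1)&\text{if }w\ne v.\end{cases}$$
\end{lemma}

\begin{proof}
Let $E=P_v\cap P_w$ be a wall. In the product coordinates of $P_v$, the element $z_w$ acts on $E$ by a translation which is not vertical. So the fibers of $P_w$ in $E$ lie within bounded distance of straight lines of some slope $s_E$. Up to sign, only finitely many slopes occur. Using disjoint collars of the boundary lines, choose a $1$-form $\omega$ on $B_v$, with $\omega$ and $d\omega$ bounded, which equals $s_E$ times the length form on the line under each wall $E$.

Fix $b_0\in B_v$, and let $\beta(b)$ be the integral of $\omega$ along $[b_0,b]$. Geodesic triangles have area less than $\pi$, so Stokes' theorem gives
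$$\beta(b')-\beta(b)=\int_{[b,b']}\omega+O(1).$$
On $P_v$ put $\tau_v(b,h)=h-\beta(b)$. This is coarsely Lipschitz, and varies by $O(1)$ along each fiber of a neighboring piece which lies in a wall of $P_v$.

For $p$ beyond a wall $E$ of $P_v$, let $\tau_v(p)$ be the value at a chosen point of the fiber $F_E(p)$. The extension is coarsely Lipschitz because projections to a boundary line are Lipschitz and send other boundary lines to bounded sets. On a piece adjacent to $P_v$ it depends only on the base point, up to $O(1)$. On every more distant piece it is constant up to $O(1)$.
\end{proof}

\subsection{The word metric on walls}

Let $X_0$ be a finite generating set of $G$, and let $V_0$ contain one vertex from each orbit. For a large integer $R$ we use the generating set
$$X=X_0\cup\{z_v^k: v\in V_0,\ 0<|k|\le R\}.$$
For $v\in V_0$, the edge from $g$ to $gz_v^k=z_{gv}^{\pm k}g$ will be called a {\em $gv$-edge}. The endpoints of a $w$-edge lie within $d_0$-distance $D$ of $P_w$, where $D$ is independent of $R$. Conversely, every point of $P_w$ is within bounded distance of a vertex meeting $w$-edges.

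We regard points of $\widetilde W$ as vertices, and paths in $\widetilde W$ as edge paths, by moving them a bounded distance. Once $R$ has been chosen, the terms $O(1)$ and the word ``near'' refer to bounds which may depend on $X$.

\begin{proposition}\label{prop:metric}
If $R$ is large enough, the following hold.
\begin{enumerate}
\item For $p\in P_v$ we have $d(p,z_v^kp)=|k|/R+O(1)$.
\item For $p,q$ in the wall $P_v\cap P_w$ we have
$$d(p,q)=\frac{|\tau_v(p)-\tau_v(q)|+|\tau_w(p)-\tau_w(q)|}{R}+O(1).$$
\item A geodesic whose endpoints are near a wall stays near that wall. The same holds for pieces.
\end{enumerate}
\end{proposition}

\begin{proof}
For the upper bound in (1), move to a nearby vertex meeting $v$-edges and follow those edges. For the upper bound in (2), note that $q$ is near some $z_v^az_w^bp$, and do this twice. By Lemma \ref{lem:tau}, the exponents $a$ and $b$ are the changes in $\tau_v$ and $\tau_w$, up to $O(1)$.

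For the lower bounds, let $v,w$ be adjacent and put $E=P_v\cap P_w$. Consider a path with $n$ edges, of which $m$ are neither $v$-edges nor $w$-edges. By Lemma \ref{lem:tau}, each of these $m$ edges changes $\tau_v$ and $\tau_w$ by an amount bounded independently of $R$.

The remaining edges form at most $m+1$ runs. A run of length $r$ multiplies its initial vertex on the left by some $z_v^az_w^b$ with $|a|+|b|\le Rr$. If it contains only $v$-edges, it lies within $D$ of $P_v$, and similarly for $w$. If it contains both kinds, then one of its vertices is within $D$ of both pieces, hence of $E$. The same is then true of the whole run, since $z_v$ and $z_w$ preserve $E$. In each case the run changes $\tau_v$ by $a$ and $\tau_w$ by $b$, up to errors independent of $R$.

There is therefore a constant $C$, independent of $R$, such that the total changes along the path satisfy
$$|\Delta\tau_v|+|\Delta\tau_w|\le R(n-m)+C(2m+1).$$
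Take $R\ge3C$. The right side is then at most $Rn-Cm+C$. This proves the lower bound in (2). The same argument with $w$ omitted proves the lower bound in (1).

If the path is a geodesic with endpoints near $E$, comparison with the upper bound in (2) gives $m=O(1)$. The $v$-edges and $w$-edges do not change $d_0$-distance to $E$, so the geodesic stays near $E$. Finally, each excursion of a geodesic out of a piece begins and ends near a single wall, which gives the statement for pieces.
\end{proof}

We fix such an $R$ from now on.

\subsection{Geodesics in a piece}

We next show that the fibers behave as if distance were a convex function along them.

\begin{proposition}\label{prop:convex}
Let $p,q\in P_v$, and put $\phi(k)=d(p,z_v^kq)$. If $k_1\le k\le k_2$, then
$$\phi(k)\le\max(\phi(k_1),\phi(k_2))+O(1).$$
\end{proposition}

The proof rests on the following lemma, which replaces geodesics by planar paths.

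\begin{lemma}\label{lem:shadow}
For $p,q\in P_v$ there is a path from $p$ to $q$ in the strip $[\bar p,\bar q]\times\R$, every point $m$ of which satisfies
$$d(p,m)+d(m,q)\le d(p,q)+O(1).$$
\end{lemma}

We call such a path a {\em shadow}.

\begin{proof}
By Proposition \ref{prop:metric}(3), a geodesic from $p$ to $q$ is near a sequence in $P_v$ with bounded steps. Keep only the terms whose base points lie in a fixed, sufficiently large neighborhood of $[\bar p,\bar q]$. Since $B_v$ is quasi-isometric to a tree, an excursion from this neighborhood returns near the point where it left. Thus consecutive remaining terms lie near a common fiber, which we may take in the strip.

Join them by a segment of that fiber and short horizontal segments. By Proposition \ref{prop:metric}(1), each point of the fiber segment lies between the two terms up to an error $O(1)$. The two terms are near a geodesic from $p$ to $q$, in the correct order, so the inequality follows.
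\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:convex}]
Write $z=z_v$ and let $j\ge0$. Take a shadow from $p$ to $z^{k-j}q$, and a shadow from $z^{-j}p$ to $z^kq$. They lie in the same strip. The second starts below the first and ends above it, so they meet at a point $m$. Exchanging their final portions gives
\begin{align*}
2\phi(k)&=d(p,z^kq)+d(z^{-j}p,z^{k-j}q)\\
&\le d(p,m)+d(m,z^kq)+d(z^{-j}p,m)+d(m,z^{k-j}q)\\
&\le\phi(k-j)+\phi(k+j)+O(1).
\end{align*}
Now let $k$ maximize $\phi$ on $[k_1,k_2]$, and let $j$ be its distance to the nearer endpoint. One of $k\pm j$ is that endpoint, and at the other $\phi$ is at most $\phi(k)$. The result follows.
\end{proof}

To apply this to word length, we must control how geodesics from the identity enter a piece. Fix a piece containing the identity, called the {\em root}. Every other piece has an {\em entry wall}, the one of its walls which faces the root.

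\begin{lemma}\label{lem:gate}
For each piece $P$ and each $y\in P$ there is a point $q(y)\in P$, depending only on $\bar y$, such that
$$|y|=|q(y)|+d(q(y),y)+O(1).$$
If $P$ is the root, then $q(y)=1$. Otherwise, let $E$ be the entry wall. Then $q(y)$ lies on the fiber $F_E(y)$ of $P$, and near the fiber $F_E(1)$ of the preceding piece.
\end{lemma}

\begin{proof}
We first observe that a geodesic from a point $p$ to a point near a wall $E$ passes near $F_E(p)$. Suppose that $p$ lies in a piece adjacent to $E$. The geodesic stays near that piece, and its base points form a sequence with bounded steps in a space quasi-isometric to a tree. It must therefore pass near the projection of $\bar p$ to the line under $E$. If $p$ is further away, apply this to a point where the geodesic enters the adjacent piece.

Now suppose $P=P_v$ is not the root, and let $E=P_u\cap P_v$ be its entry wall. The fibers $F_E(1)$ of $P_u$ and $F_E(y)$ of $P_v$ lie near non-parallel lines in $E$. Choose $q=q(y)$ on the second and near the first.

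A geodesic from $1$ to $y$ passes near $E$. By the observation, it passes near a point $e\in F_E(1)$, and then near a point $e'\in F_E(y)$. We have $\tau_v(e)=\tau_v(q)+O(1)$ and $\tau_u(e')=\tau_u(q)+O(1)$. Proposition \ref{prop:metric}(2) therefore gives $d(e,e')=d(e,q)+d(q,e')+O(1)$, and the lemma follows.
\end{proof}

Combining the last three results gives the two facts used in the next section.

\begin{corollary}\label{cor:tools}
\begin{enumerate}
\item On any segment of a fiber, word length exceeds the larger of its values at the endpoints by at most $O(1)$.
\item Every point $m$ on a shadow from $y$ to $q(y)$ satisfies
$$|m|\le|y|-d(y,m)+O(1).$$
\end{enumerate}
\end{corollary}

\section{Convexity properties of $3$-manifold groups}\label{sec:convexity}

\begin{theorem}\label{thm:main}
Let $M$ be a closed orientable $3$-manifold. Then $\pi_1(M)$ is almost convex with respect to some finite generating set if and only if no prime summand of $M$ is a Sol manifold.
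\end{theorem}

We prove this by treating graph manifolds, hyperbolic pieces and Sol summands in turn.

\subsection{Graph manifold groups are almost convex}

\begin{proposition}\label{prop:graph}
The fundamental group of a graph manifold is almost convex with respect to the generating set $X$ of Section \ref{sec:geodesics}.
\end{proposition}

We verify the condition of Lemma \ref{lem:robust}. Below, $K_1,K_2,\dots$ depend on $K$, while the terms $O(1)$ do not. Since balls in the Cayley graph are finite, it is enough to bound the diameter of the paths we construct in terms of $K$.

\begin{lemma}\label{lem:step}
Let $y\in P$ be within distance $K$ of the entry wall $E$ of $P$. Then $y$ is joined to $E$ by a path of diameter at most $K_1$ on which word length is at most $|y|+O(1)$.
\end{lemma}

\begin{proof}
The segment from $\bar y$ to the base point of $q(y)$ has length bounded in terms of $K$. So each point of the strip over it is within some distance $K_2$ of $E$, and also of the point at the same height on the fiber through $y$.

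Follow a shadow from $y$ towards $q(y)$. If it arrives before its height has changed by a given amount $T$, we are done by Corollary \ref{cor:tools}(2). Otherwise we reach a point $m$ with $|m|\le|y|-T/R+K_2+O(1)$. We take $T=2RK_2$, and continue from $m$ to $E$ by a path of length at most $K_2$.
\end{proof}

\begin{lemma}\label{lem:piece}
Let $y,y'$ lie in a piece $P$, with $d(y,y')\le K$. Then they are joined by a path of diameter at most $K_3$ on which word length is at most $\max(|y|,|y'|)+O(1)$.
\end{lemma}

\begin{proof}
Consider the segments in the base from $\bar y$ and $\bar y'$ to the base points of $q(y)$ and $q(y')$. They have a common endpoint if $P$ is the root, and otherwise they are perpendicular to a common boundary line. By the geometry of $\HH^2$, there is $K_4$ for which one of the following holds.
\begin{enumerate}
\item[(a)] The segments contain points $b,b'$ at distance $O(1)$ from each other, and within $K_4$ of $\bar y$ and $\bar y'$.
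\item[(b)] The piece $P$ is not the root, and both segments have length at most $K_4$.
\end{enumerate}
Follow shadows from $y$ to $q(y)$ and from $y'$ to $q(y')$. In case (a), stop when they first reach the fibers over $b$ and $b'$. In case (b), continue to the end. The base points visited stay within $K_4$ of their starting positions. Let $T$ be a large integer, to be chosen in terms of $K$.

Suppose first that along one of these paths, say the one from $y$, the height changes by $T$. Let $m$ be the first point where this happens. Let $z$ generate the fiber group of $P$, with its sign chosen so that $m$ and $z^Ty$ have the same height. Then $d(m,z^Ty)\le K_5$, independently of $T$. By Corollary \ref{cor:tools}(2) and Proposition \ref{prop:metric}(1),
$$|z^Ty|\le|y|-T/R+2K_5+O(1).$$
Take $T\ge R(2K_5+K)$. Since $d(z^Ty,z^Ty')\le K+O(1)$, word length is at most $|y|+O(1)$ on a geodesic from $z^Ty$ to $z^Ty'$. We join $y$ to $z^Ty$, and $y'$ to $z^Ty'$, along their fibers. Corollary \ref{cor:tools}(1) gives the required bound on these two segments.

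Otherwise both paths have diameter bounded in terms of $K$, and they satisfy the required bound by Corollary \ref{cor:tools}(2). Their endpoints lie near a common fiber. In case (a) this is a fiber of $P$. In case (b) it is the fiber $F_E(1)$ of the preceding piece, by Lemma \ref{lem:gate}. We join the endpoints along this fiber and apply Corollary \ref{cor:tools}(1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:graph}]
Let $d(y,y')\le K$, and choose pieces containing $y$ and $y'$. Let $P$ be the median, in the tree, of these two pieces and the root. A geodesic from $y$ to $y'$ passes near $P$. Hence $y$ is within $K+O(1)$ of $P$, and the number of walls between its piece and $P$ is at most some $K_6$.

We claim that $y$ is joined to $P$ by a path of diameter bounded in terms of $K$, on which word length is at most $|y|+O(1)$. Repeated use of Lemma \ref{lem:step} alone would accumulate an error at each wall, so we first make room for these errors.

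Follow a geodesic from $y$ towards the identity for $L$ steps, stopping early if it comes near $P$. If it stops early, the claim holds. Otherwise it ends at a point $y_1$ with $|y_1|=|y|-L$. By Proposition \ref{prop:metric}(3), $y_1$ is near a piece on the path in the tree between $P$ and the piece containing $y$. At most $K_6$ applications of Lemma \ref{lem:step} now lead from $y_1$ to $P$. Each starts at a distance from the next wall which is bounded in terms of $K$ and $L$. Each raises word length by $O(1)$, regardless of that distance. Taking $L$ to be a sufficiently large multiple of $K_6$ proves the claim.

The same claim holds for $y'$. The two resulting points of $P$ are at a distance bounded in terms of $K$, and we join them by Lemma \ref{lem:piece}.
\end{proof}

\subsection{Hyperbolic pieces}

The next result is the analog for almost convexity of a theorem of Antol\'{\i}n and Ciobanu \cite{ac} on the falsification by fellow traveller property.

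\begin{proposition}\label{prop:relhyp}
Let $G$ be finitely generated, torsion-free and hyperbolic relative to $H_1,\dots,H_r$. If each $H_i$ is almost convex for some finite generating set, then so is $G$.
\end{proposition}

\begin{proof}
Let $Y$ be a finite symmetric generating set of $G$. By \cite[Lemma 5.3]{ac}, there is a finite set $Y'\subset\bigcup H_i$ with the following property. For every finite symmetric $X$ with $Y\cup Y'\subset X\subset Y\cup\bigcup H_i$, word length in $X$ restricts on $H_i$ to word length in $X\cap H_i$. We form $X$ by adjoining to $Y$ a large ball in an almost convex word metric on each $H_i$. Distinct $H_i$ intersect trivially, so $X\cap H_i$ is that ball. Thus each coset $gH_i$ is isometrically embedded and almost convex.

By Dru\c{t}u and Sapir \cite[Section 8]{ds}, there are $\sigma,\delta$ such that every geodesic triangle satisfies one of two conditions.
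\begin{enumerate}
\item Some ball of radius $\sigma$ meets all three sides.
\item The $\sigma$-neighborhood of some coset $Q=gH_i$ meets all three sides. At each vertex, the points where the two sides leaving that vertex first enter the neighborhood are at most $\delta$ apart.
\end{enumerate}
Apply this to a triangle with vertices $1,y,y'$, where $d(y,y')\le K$. In the first case, move from $y$ and $y'$ towards the identity until reaching the ball, and cross it. This takes at most $2K+O(1)$ steps and raises word length by $O(1)$.

In the second case, move from $y$ and $y'$ towards the identity until reaching points $m,m'$ in the neighborhood of $Q$. Each move takes at most $K+\delta$ steps. Let $e\in Q$ be near the points where the two sides from the identity enter the neighborhood. Then $|m|=|e|+d(e,m)+O(1)$, and likewise for $m'$. Since $Q$ is almost convex, $m$ and $m'$ are joined by a path of length bounded in terms of $K$, whose distance from $e$ never exceeds $\max(d(e,m),d(e,m'))+O(1)$. On this path word length is at most $\max(|m|,|m'|)+O(1)$. Lemma \ref{lem:robust} now applies.
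\end{proof}

\subsection{Seesaw words in Sol summands}

We adapt the argument of \cite{cfgt} to the metric which a free product induces on a factor.

\begin{proposition}\label{prop:sol}
Let $G=H*H'$ be finitely generated, where $H$ is the fundamental group of a closed Sol manifold. Then $G$ is not almost convex for any finite generating set.
\end{proposition}

\begin{proof}
Suppose that it is. Let $\pi(g)\in H$ be the initial syllable of $g$ if that syllable lies in $H$, and $1$ otherwise. If two adjacent vertices have different images under $\pi$, then both are near their images. So $\pi$ is coarsely Lipschitz, and every path from $1$ to $g$ passes near $\pi(g)$. In particular $|\pi(g)|\le|g|+O(1)$.

Move $\pi$ a bounded distance so that it takes values in a finite index subgroup $H_0=\Z^2\rtimes\Z$ of $H$, where the monodromy has eigenvalues $\mu^{\pm1}$ with $\mu>1$. Write $h\colon H_0\to\Z$ for height. Let $s\in(0,\infty)$ be the limit superior of $|h(g)|/|g|$ as $g\to\infty$ in $H_0$. Given $0<\epsilon<s/2$, choose $t\in H_0$ of height $m>0$ with $|t|\le m/(s-\epsilon)$. Fix a nontrivial $a\in\Z^2$, and consider
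$$w=(t^nat^{-n})(t^{-n}at^n)\in\Z^2.$$
Both eigencoordinates of $w$ are comparable to $\mu^{mn}$. Its two factors commute, so for $0\le j\le n$ both $wt^j$ and $wt^{-j}$ have length at most $(4n-j)|t|+O(1)$. Here and below, $O(1)$ may depend on $t$ and $\epsilon$, but not on $n$ or $j$.

Join these two elements as in Lemma \ref{lem:linear}, and apply $\pi$. We find $u\in H_0$ of height $O(1)$ with
$$|u|\le(4n-j)|t|+O(1),\qquad d(u,w)\le C_1j|t|+O(1).$$
Since $|t|\le2m/s$, the $\Z^2$-coordinates of $u$ and $w$ differ by at most $\mu^{C_2jm+O(1)}$. The constants $C_1$ and $C_2\ge1$ do not depend on $t$ or $\epsilon$. Put $\eta=1/(2C_2)$ and $j=\lfloor\eta n\rfloor$. For large $n$, both eigencoordinates of $u$ are then comparable to $\mu^{mn}$.

A geodesic from $1$ to $u$ projects under $\pi$ to a sequence of $O(n)$ bounded steps in $H_0$, whose terms are near the geodesic, in order. A step at height $k$ changes the two eigencoordinates by $O(\mu^k)$ and $O(\mu^{-k})$. The sequence must therefore rise above $mn-O(\log n)$ and fall below $-mn+O(\log n)$ before returning to height $O(1)$. This gives $|u|\ge4mn/(s+\epsilon)-O(\log n)$. Letting $n\to\infty$ yields
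$$\frac4{s+\epsilon}\le\frac{4-\eta}{s-\epsilon},$$
which is false for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $\pi_1(M)$ is the free product of the groups of the prime summands. If one summand is a Sol manifold, apply Proposition \ref{prop:sol}.

For the converse, free products of almost convex groups are almost convex \cite{cannon}, so we may assume that $M$ is prime. If $M$ is geometric, the result is due to Shapiro and Stein \cite{ss}. If its decomposition consists of Seifert manifolds, we use Proposition \ref{prop:graph}.

Otherwise $\pi_1(M)$ is torsion-free and hyperbolic relative to the groups of the maximal graph manifolds in $M$, together with those of the cutting surfaces adjacent to no Seifert piece \cite{dahmani,bw}. The former are almost convex by Proposition \ref{prop:graph}. The latter are Euclidean, hence almost convex \cite{cannon}. Proposition \ref{prop:relhyp} completes the proof.
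\end{proof}

\section{Cone types in more general groups}\label{sec:cones}

Let $L$ be a set of geodesic words which is closed under taking subwords. The {\em future} of $u\in L$ is the set of words $v$ with $uv\in L$. The language $L$ is regular exactly when its words have finitely many different futures. When $L$ consists of all geodesics, the futures are the {\em cone types} of $(G,X)$. We also consider the {\em shortlex language}, which contains the lexicographically least geodesic for each element.

The two geodesics to a lamplighter seesaw word form a loop with no shortcuts. Along such a loop, geodesics starting at different points stop being geodesic at different points, and so have different futures. This observation underlies \cite{cet}. Kapovich \cite{kapovich} and Hoda \cite{hoda} relate loops of this kind to finite presentability. The following theorem comes from making the observation quantitative.

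\begin{theorem}\label{thm:cones}
Let $G$ be a group with finite generating set $X$.
\begin{enumerate}
\item If the language of all geodesics, or a shortlex language, is regular, then $G$ is finitely presented.
\item If $(G,X)$ has $N$ cone types, then $G$ has a finite presentation whose Dehn function is at most $n^{(2N+2)\ln n+1}$.
\item If $(G,X)$ has finitely many cone types, then it is minimally almost convex.
\end{enumerate}
\end{theorem}

All three parts follow from one lemma.

\begin{lemma}\label{lem:window}
Suppose that $L$ contains the empty word and that its words have $N$ futures. Then every word $w$ of length $\ell\ge1$ representing the identity has a subword outside $L$ of length at most $N(\ell+4)/(2N+2)$.
\end{lemma}

\begin{proof}
Write $w[i,j]$ for the subword between positions $i$ and $j$, and put $h=\lfloor\ell/2\rfloor$. No subword longer than $h$ is geodesic. Let $m\le h$ be the largest integer such that all subwords of length $m$ lie in $L$.

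For $0\le i\le m$, let $e(i)$ be the largest $j$ with $w[i,j]\in L$. Since $i+m\le\ell$, we have $i+m\le e(i)\le i+h$. The value $e(i)$ is determined by the future of $w[i,m]$. So at most $h-m+1$ indices $i$ give the same future, and
$$m+1\le N(h-m+1).$$
Thus $m+1\le N(h+2)/(N+1)$. Some subword of length $m+1$ lies outside $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cones}]
Let $L$ be either language, with $N$ futures, and put $\theta=1-1/(2N+2)$. Let $w$ be a relation of length $\ell\ge8N$. Take the subword $u$ given by Lemma \ref{lem:window}, and a word $v\in L$ representing the same element. The relation $uv^{-1}$ has length at most
$$\frac{N(\ell+4)}{N+1}\le\theta\ell.$$
Replacing $u$ by $v$ turns $w$ into a relation which is earlier in the shortlex order. By induction on that order, every relation follows from those of length less than $8N$. This proves (1).

If $L$ consists of all geodesics, then $v$ is strictly shorter than $u$. The Dehn function $\delta$ of the presentation just obtained therefore satisfies $\delta(n)\le1$ for $n<8N$, and
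$$\delta(n)\le\delta(n-1)+\delta(\lfloor\theta n\rfloor)\qquad(n\ge8N).$$
Hence $\delta(n)\le n\max\{1,\delta(\lfloor\theta n\rfloor)\}$. At most $(2N+2)\ln n+1$ iterations reduce the argument to $1$ or less, which proves (2).

For (3), it suffices to consider $y,y'$ of length $n$ with a common neighbor $z$ of length $n+1$. Form a loop of length $2n+2$ which follows a geodesic from $1$ through $y$ to $z$, and returns along a geodesic through $y'$. By Lemma \ref{lem:window}, it has a non-geodesic subword of length $\lambda\le N(n+3)/(N+1)$.

This subword must contain $z$ in its interior. It therefore runs between points of lengths $n-i$ and $n-j$, where $i,j\ge0$ and $\lambda=i+j+2$. A geodesic between these points has length at most $i+j+1$. Each of its vertices has word length at most $n+\frac12$, so it lies in $B(n)$. We obtain a path from $y$ to $y'$ in $B(n)$ of length at most $2\lambda-3$, which is less than $2n$ for large $n$.
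\end{proof}

\begin{corollary}
The following groups have infinitely many cone types with respect to every finite generating set.
\begin{enumerate}
\item Every finitely generated wreath product $A\wr B$ with $A$ nontrivial and $B$ infinite. These groups also have no regular shortlex language.
\item The Baumslag--Solitar groups $BS(p,q)$ with $pq\ne0$ and $|p|\ne|q|$, lattices in Sol, $SL_3(\Z)$, and $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$ for $n\ge3$.
\end{enumerate}
\end{corollary}

\begin{proof}
The groups in (1) are not finitely presented \cite{baumslag}. Those in (2) have Dehn functions which are at least exponential \cite{gersten,echlpt,bv}.
\end{proof}

For earlier results on the solvable examples, see Groves \cite{groves} and Warshall \cite{warshall}. We do not know whether the bound in Theorem \ref{thm:cones}(2) can be made polynomial, or whether (3) can be strengthened to almost convexity.

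\end{document}
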